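\documentclass[12pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\per}{\mathrm{per}}

\begin{document}
\title{Sharp rate in the Imry--Ma theorem for planar spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finite range spin systems on $\Z^2$ in which a local observable is coupled to a quenched random field. Aizenman and Wehr \cite{AW} proved that the spatial average of this observable forgets the boundary condition. Dario, Harel and Peled \cite{DHP} bounded the boundary effect in a box of side $L$ by an inverse power of $\log\log L$. We prove that it is $O((\log L)^{-3/4})$, uniformly in the temperature and with no monotonicity assumption, and that this rate is optimal for the class. It follows that the zero temperature correlation length of the planar Potts model in a random field of strength $\lambda$ is $\exp(\Theta(\lambda^{-4/3}))$. For the four dimensional random field $O(n)$ model we obtain the rate $(\log L)^{-1/2}$.
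\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two dimensional spin systems in a quenched random field. The spins $\sigma_v$, $v\in\Z^2$, take values in a compact metric space $S$, equipped with a Borel probability measure $\kappa$. To each vertex we attach the term
\[
U_v(\sigma):=\Psi_v(\sigma)+\eta_vf_v(\sigma),
\]
where $\Psi_v$ is the interaction, $f_v$ is an observable and $\eta_v\in\R$ is the random field. Fix an integer $R\ge1$ and let $Q_R:=[-R,R]^2\cap\Z^2$. A box $\Lambda$ of side $L$ is a translate of $\{1,\dots,L\}^2$, and its interior is $\Lambda^\circ:=\{v:v+Q_R\subseteq\Lambda\}$. The Gibbs measure in $\Lambda$ at inverse temperature $\beta\in(0,\infty)$, with boundary condition $\tau\in S^{\Z^2}$, is
\begin{equation}\label{e.Gibbs}
d\mu_\Lambda^\tau=\frac1{Z_\Lambda^\tau}\exp\Big[\beta\sum_{v\in\Lambda}U_v(\sigma)\Big]\prod_{v\in\Lambda^\circ}\kappa(d\sigma_v)\prod_{v\notin\Lambda^\circ}\delta_{\tau_v}(d\sigma_v).
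\end{equation}
We write $\langle\cdot\rangle_\Lambda^\tau$ for its expectation, and keep $\E$ and $\P$ for the disorder.

The following is assumed for some constants $0<\lambda\le J$ and every $v$.
\begin{enumerate}
\item[(i)] \emph{Locality}: $\Psi_v$ and $f_v$ are continuous functions of the spins in $v+Q_R$. The function $f_v$ is deterministic and $|f_v|\le1$.
\smallskip
\item[(ii)] \emph{Independence}: the $\Psi_v$ may be random. All the $\Psi_v$ and $\eta_v$ are mutually independent, and $\E\big[\|\Psi_v\|_\infty+|\eta_v|\big]\le J$.
\smallskip
\item[(iii)] \emph{Regularity}: $\eta_v$ has an absolutely continuous density $p_v$ on $\R$, with Fisher information $\int (p_v')^2/p_v\le\lambda^{-2}$.
\end{enumerate}
Condition (iii) holds for a Gaussian of variance $\lambda^2$, and also for suitable compactly supported laws. Further components of the disorder can be placed in $\Psi_v$. Thus the class contains the random field Potts model, the Edwards--Anderson spin glass (with $f_v=\sigma_v\sigma_{v+e_1}$) and the random bond Potts model. Translation invariance is not required. Set
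\[
M_\Lambda^\tau:=\frac1{|\Lambda|}\sum_{v\in\Lambda}\langle f_v\rangle_\Lambda^\tau,\qquad M_\Lambda^+:=\sup_\tau M_\Lambda^\tau,\qquad M_\Lambda^-:=\inf_\tau M_\Lambda^\tau .
\]
We call $M_\Lambda^+-M_\Lambda^-$ the boundary effect. The extremal boundary conditions may depend on the disorder.

Imry and Ma \cite{IM} predicted in 1975 that an arbitrarily weak random field destroys long range order in dimensions $d\le2$, and in dimensions $d\le 4$ if the symmetry is continuous. Aizenman and Wehr \cite{AW} proved this for a wide class of systems, by an ergodic argument that gives no rate. For a recent extension to the hard-core gas see \cite{ACHP}. Much more is known for the planar random field Ising model. Chatterjee \cite{Ch} found the first rate, Aizenman and Peled \cite{AP} proved a power law, and exponential decay was established by Ding and Xia \cite{DX} and by Aizenman, Harel and Peled \cite{AHP}. Ding and Wirth \cite{DW} showed that the boundary effect becomes small at the length scale $\exp(\Theta(\lambda^{-4/3}))$. Their lower bound, proved at zero temperature, was extended to low temperatures by Ding and Zhuang \cite{DZ}. All these upper bounds use the monotonicity of the Ising model in its boundary condition.

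What is the rate without monotonicity? The best answer we know of is due to Dario, Harel and Peled \cite{DHP}. In both marginal cases, namely general systems in $d=2$ and continuous symmetry in $d=4$, they bound the boundary effect by an inverse power of $\log\log L$. They work with Gaussian fields, and they allow certain infinite range interactions which we do not treat. Our main result identifies the optimal rate in the plane.

\begin{theorem}\label{t.main}
Assume \textup{(i)--(iii)}. There exists $C=C(R)<\infty$ such that, for every $\beta$ and every box $\Lambda$ of side $L\ge2$,
\begin{equation}\label{e.main}
\E\big[M_\Lambda^+-M_\Lambda^-\big]\le\frac{CJ}{\lambda(\log L)^{3/4}} .
\end{equation}
Moreover, there is a deterministic number $a_\Lambda$ such that for all $t>0$,
\begin{equation}\label{e.conc}
\P\Big(\sup_\tau|M_\Lambda^\tau-a_\Lambda|>\frac{CJ}{\lambda(\log L)^{3/4}}+t\Big)\le2e^{-t^2L/8}.
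\end{equation}
Conversely, there is an absolute constant $c>0$ with the following property. For all $R,J,\lambda$ and $L\ge2$, there are a translation invariant system satisfying \textup{(i)--(iii)} and a value of $\beta$ for which
\begin{equation}\label{e.converse}
\E\big[M_\Lambda^+-M_\Lambda^-\big]\ge c\min\Big\{1,\frac{J}{\lambda(\log L)^{3/4}}\Big\}.
\end{equation}
\end{theorem}

A particular model may of course do better as $L\to\infty$, as the Ising model does. Remark \ref{r.single} shows, however, that a single Hamiltonian can defeat any prescribed rate $o((\log L)^{-3/4})$. When $S$ is finite, the measures \eqref{e.Gibbs} converge as $\beta\to\infty$ and only finitely many boundary conditions matter. In that case \eqref{e.main} extends to $\beta=\infty$ by bounded convergence.

A first consequence concerns the random field Potts model. Here $S=\{1,\dots,q\}$, $\kappa$ is uniform, $R=1$, $f_v=\indc_{\{\sigma_v=1\}}$ and
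\[
U_v(\sigma)=\sum_{i=1}^2\indc_{\{\sigma_v=\sigma_{v+e_i}\}}+\lambda\sum_{j=1}^qg_v^j\indc_{\{\sigma_v=j\}},
\]
with independent standard Gaussians $g_v^j$. Define the correlation length $\mathcal L_\beta(\lambda)$ as the least $L\ge2$ for which $\E[M_\Lambda^+-M_\Lambda^-]\le\frac12$.

\begin{corollary}\label{c.Potts}
For every $q\ge2$ there are $c,C\in(0,\infty)$ such that, for $0<\lambda\le1$,
\[
\sup_{0<\beta\le\infty}\mathcal L_\beta(\lambda)\le\exp\big(C\lambda^{-4/3}\big),\qquad \mathcal L_\infty(\lambda)\ge\exp\big(c\lambda^{-4/3}\big).
\]
\end{corollary}

The new statement is the upper bound for $q\ge3$. The lower bound is a quick consequence of \cite{DW}.

A second consequence measures how much a first order transition is rounded. Fix $\tau$, and let $m_\Lambda(h)$ be the value of $\E M_\Lambda^\tau$ when every $\eta_v$ is replaced by $\eta_v+h$.

\begin{corollary}\label{c.round}
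Assume \textup{(i)--(iii)}, and let $|h|,|h'|\le J$. If $r:=\min\{L,\lambda/|h-h'|\}\ge4$, then
\[
|m_\Lambda(h)-m_\Lambda(h')|\le\frac{C(R)\,J}{\lambda(\log r)^{3/4}} .
\]
\end{corollary}

We also treat the other marginal case. The random field $O(n)$ model on $\Z^4$ is defined by \eqref{e.Gibbs} with four dimensional boxes, $R=1$, $\kappa$ the uniform measure on the unit sphere of $\R^n$, and
\[
U_v(\sigma)=\sum_{i=1}^4\sigma_v\cdot\sigma_{v+e_i}+\lambda g_v\cdot\sigma_v .
\]
The $g_v$ are independent standard Gaussian vectors in $\R^n$. We take $f_v=\sigma_v$, so that $M_\Lambda^\tau\in\R^n$ is the magnetization.

\begin{theorem}\label{t.four}
For $n\ge2$ there exists $C=C(n)<\infty$ such that, for all $\beta,\lambda\in(0,\infty)$ and every box $\Lambda\subseteq\Z^4$ of side $L\ge2$,
\[
\E\Big[\sup_\tau|M_\Lambda^\tau|^2\Big]^{1/2}\le\frac{C(\lambda+\lambda^{-1})}{(\log L)^{1/2}} .
\]
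\end{theorem}

We make no claim that the exponent $1/2$ is optimal.

Where does the exponent $3/4$ come from? Our argument resembles the scheme of Wu's local central limit theorem for gradient fields \cite{Wu}. There the height at a point is split into about $\log L$ nearly independent increments, one for each scale. Each scale is also probed by a pair of opposite deformations of Mermin--Wagner type, whose first order costs cancel. Here we deform a domain wall.

Suppose two states have averages that differ by $\delta$, and glue them along a curve crossing the box. On each of $K\asymp\log L$ scales, bend the curve up or down with slope $\eps$. Push the random field up or down in the region swept, so as to favor the state that receives this region. The slope of the final curve is a sum of $K$ independent increments, so the wall costs $O(JL)$ as long as $\eps\le K^{-1/2}$. The gains do not cancel: each scale contributes an amount of order $\delta\lambda L\sqrt\eps$. Balancing the two gives $\delta\lambda K^{3/4}\lesssim J$.

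Curves of this kind go back to the grid matching theorem of Leighton and Shor \cite{LS}, and Ding and Wirth \cite{DW} brought them to the Ising model. Convexity of the free energy and shifts of the field are the basic tools of \cite{AW,Ch,DHP}. The obstacle for a general system is that a field pushed on all scales is very atypical, so nothing is known about its Gibbs states. Two new steps remove this obstacle. First, we filter each push through a Metropolis rule, after which the new field has \emph{exactly} the original law. Second, we show that the rejected pushes cost at most a quarter of the boundary effect on a smaller scale. This yields a recursion that can be iterated.

Theorem \ref{t.four} rests on a similar recursion. Its input on each scale is a Bogoliubov inequality of the kind used by Mermin and Wagner \cite{MW} and, for random fields, by Schuster \cite{Sch}. We combine it with the inequality of Schwartz and Soffer \cite{SS}.

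\medskip
\textbf{Open Question:} It is conjectured in \cite{DHP} that in the plane the individual values $\langle f_v\rangle^\tau_\Lambda$, and not only their average, forget the boundary condition. Our method does not reach this, because the direction of each push is chosen without looking at the states.
\medskip

The next section states the recursions and deduces the results above from them. Section \ref{s.prelim} collects some elementary tools. The curve is built in Section \ref{s.curve} and the field is shifted along it in Section \ref{s.shift}. Section \ref{s.MW} deals with four dimensions, and the lower bounds are proved in the appendix.

\section{Estimates for the boundary effect}\label{s.est}

The first lemma compares a box with its sub-boxes. It applies to both the planar systems ($d=2$) and the $O(n)$ model ($d=4$).

\begin{lemma}\label{l.blocks}
Let $\Lambda$ be a box of side $L$. For every box $B\subseteq\Lambda$,
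\begin{equation}\label{e.DLR}
\frac1{|B|}\sum_{v\in B}\langle f_v\rangle_\Lambda^\tau=\int M_B^\sigma\,d\mu_\Lambda^\tau(\sigma),
\end{equation}
and the function $\sigma\mapsto M_B^\sigma$ depends only on the disorder in $B$. If $\ell\le L$ and $\mathcal B$ is a family of $\lfloor L/\ell\rfloor^d$ disjoint boxes of side $\ell$ in $\Lambda$, then
\begin{equation}\label{e.blocks}
\Big|M_\Lambda^\tau-\frac1{|\mathcal B|}\sum_{B\in\mathcal B}\int M_B^\sigma\,d\mu_\Lambda^\tau(\sigma)\Big|\le\frac{2d\ell}L .
\end{equation}
\end{lemma}

Fix $R,J,\lambda$. Let $\Phi(L)\in[0,2]$ be the supremum of $\E[M_\Lambda^+-M_\Lambda^-]$ over all systems satisfying (i)--(iii), all $\beta$ and all boxes of side $L$. The following is the main estimate of the paper.

\begin{lemma}\label{l.rec}
There exists $C=C(R)<\infty$ such that, for all integers $K,\ell\ge1$,
\[
\Phi(64^K\ell)\le\frac14\Phi(\ell)+\frac{CJ}{\lambda K^{3/4}} .
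\]
\end{lemma}

For the $O(n)$ model, fix $\beta$ and $\lambda$. Put $\gamma:=\lambda+\lambda^{-1}$, and let $X(L)^2:=\E[\sup_\tau|M_\Lambda^\tau|^2]$ for a box of side $L$.

\begin{lemma}\label{l.rec4}
There exists $C=C(n)<\infty$ such that, for all integers $\ell\ge64$,
\[
X(\ell^8)^4\le\frac{C\gamma^2X(\ell)^2}{\log\ell}+\frac{C\gamma^4}{\ell^2}.
\]
\end{lemma}

We postpone the proofs of these lemmas and first derive the results of the introduction.

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $K_j:=2^j$, $\ell_j:=64^{K_j}$ and $x_j:=K_j^{3/4}\Phi(\ell_j)$. Since $\ell_{j+1}=64^{K_j}\ell_j$, Lemma \ref{l.rec} gives
\[
x_{j+1}\le2^{3/4}\Big(\frac{x_j}4+\frac{CJ}\lambda\Big)\le\frac{x_j}2+\frac{2CJ}\lambda .
\]
As $x_0\le2$ and $J\ge\lambda$, we obtain $x_j\le CJ/\lambda$ for all $j$, with a larger $C$.

For $L<\ell_0^2$, both \eqref{e.main} and \eqref{e.conc} are trivial if $C$ is large and $a_\Lambda=0$. Otherwise choose $\ell=\ell_j$ with $\ell^2\le L<\ell^4$. Then
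\begin{equation}\label{e.choice}
\Phi(\ell)+\frac{8\ell}L\le\frac{CJ}{\lambda(\log L)^{3/4}} .
\end{equation}
Take $\mathcal B$ as in Lemma \ref{l.blocks} and put $\bar M^\pm:=|\mathcal B|^{-1}\sum_{B\in\mathcal B}M_B^\pm$. By \eqref{e.blocks}, for every $\tau$,
\begin{equation}\label{e.sandwich}
\bar M^--\frac{4\ell}L\le M_\Lambda^\tau\le\bar M^++\frac{4\ell}L,\qquad\text{and}\qquad 0\le\E\bar M^+-\E\bar M^-\le\Phi(\ell).
\end{equation}
Together with \eqref{e.choice} this proves \eqref{e.main}.

Each of $\bar M^\pm$ is an average of $|\mathcal B|\ge L/4$ independent variables with values in $[-1,1]$. By Hoeffding's inequality, each of the events $\{\bar M^+>\E\bar M^++t\}$ and $\{\bar M^-<\E\bar M^--t\}$ has probability at most $e^{-t^2L/8}$. This gives \eqref{e.conc} with $a_\Lambda:=\E\bar M^+$. The bound \eqref{e.converse} is proved in Appendix \ref{s.lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.Potts}]
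Take $\eta_v=\lambda g_v^1$ and put all the other terms in $\Psi_v$. For $\lambda\le1$, conditions (i)--(iii) hold with $J=q+2$. The right side of \eqref{e.main} is at most $\frac12$ once $\log L\ge C(q)\lambda^{-4/3}$, which proves the upper bound. The lower bound is proved in Appendix \ref{s.lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.round}]
Both shifted systems satisfy (i)--(iii) with $2J$ in place of $J$. Use \eqref{e.sandwich} with $\ell=\lfloor\sqrt r\rfloor$. It places $m_\Lambda(h)$ within $4\ell/L$ of the interval $[\E\bar M^-,\E\bar M^+]$, whose length is at most $CJ\lambda^{-1}(\log\ell)^{-3/4}$ by \eqref{e.main}. The same holds for $h'$.

When $h$ is changed to $h'$, the law of the field in a box of side $\ell$ moves by at most $\ell|h-h'|/(2\lambda)$ in total variation, by Lemma \ref{l.TV} below. So the endpoints of the interval move by at most $\ell|h-h'|/\lambda$. We conclude by noting that $8\ell/L+\ell|h-h'|/\lambda\le9r^{-1/2}$ and $\log\ell\ge\frac14\log r$.
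\end{proof}

\begin{proof}[Proof of Theorem \ref{t.four}]
Let $\ell_j:=64^{8^j}$ and $y_j:=\gamma^{-2}X(\ell_j)^2\log\ell_j$. Lemma \ref{l.rec4} gives $y_{j+1}^2\le C(y_j+1)$. Since $y_0\le\log64$, the sequence $(y_j)$ is bounded by a constant depending only on $n$. The claim is trivial for $L<\ell_0^2$. Otherwise choose $\ell=\ell_j$ with $\ell^2\le L<\ell^{16}$. By \eqref{e.blocks} and Minkowski's inequality,
\[
X(L)\le X(\ell)+\frac{8\ell}L\le\frac{C\gamma}{(\log L)^{1/2}}. \qedhere
\]
\end{proof}

Lemma \ref{l.blocks} is proved in Section \ref{s.prelim}, Lemma \ref{l.rec} in Section \ref{s.shift}, and Lemma \ref{l.rec4} in Section \ref{s.MW}.

\section{Preliminaries and Notation}\label{s.prelim}

We write $|u|$ for the Euclidean norm of a vector. For a set $A$ of vertices of a graph, $\partial A$ is the set of edges with exactly one endpoint in $A$. The quantity $M_\Lambda^\tau$ is continuous in $\tau$, so the suprema over $\tau$ may be restricted to a fixed countable set. In particular they are measurable, and they are attained up to any prescribed error by measurable functions of the disorder.

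\begin{proof}[Proof of Lemma \ref{l.blocks}]
We have $B^\circ\subseteq\Lambda^\circ$, and every term $U_v$ that involves a spin in $B^\circ$ has $v\in B$. Hence, under $\mu_\Lambda^\tau$, the conditional law of the configuration given the spins outside $B^\circ$ is $\mu_B^\sigma$. This gives \eqref{e.DLR}. The measure $\mu_B^\sigma$ involves only the terms $U_v$ with $v\in B$. Finally, the boxes of $\mathcal B$ cover all but a fraction at most $d\ell/L$ of $\Lambda$, and $|f_v|\le1$. This gives \eqref{e.blocks}.
\end{proof}

For a finite set $D$, let $p_D(x):=\prod_{v\in D}p_v(x_v)$ be the density of $(\eta_v)_{v\in D}$.

\begin{lemma}\label{l.TV}
For every $u\in\R^D$,
\[
r_D(u):=\frac12\int|p_D(x+u)-p_D(x)|\,dx\le\frac{|u|}{2\lambda},\qquad\text{and}\qquad r_D(-u)=r_D(u).
\]
\end{lemma}

\begin{proof}
The symmetry follows by a change of variables. The variables $(p_v'/p_v)(\eta_v)$ are independent and centered, with variances at most $\lambda^{-2}$. Therefore
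\[
2r_D(u)\le\int|u\cdot\nabla p_D|=\E\Big|\sum_{v\in D}u_v\frac{p_v'}{p_v}(\eta_v)\Big|\le\frac{|u|}\lambda. \qedhere
\]
\end{proof}

Now fix a planar box $\Lambda$ and a realization of $\Psi$, and regard the free energy
\[
F^\tau(\eta):=\beta^{-1}\log Z_\Lambda^\tau
\]
as a function of $\eta\in\R^\Lambda$. It is convex, and its partial derivative in $\eta_v$ is $\langle f_v\rangle_\Lambda^\tau$.

For $A\subseteq\Lambda$, define the \emph{seam} $\Sigma(A)$ as the set of $v\in\Lambda$ for which $v+Q_R$ is contained neither in $\Lambda^\circ\cap A$ nor in $\Lambda^\circ\setminus A$. Such a vertex is either within distance $2R$ of the complement of $\Lambda$, or else $v+Q_R$ contains an edge joining $A$ to $\Lambda\setminus A$. Thus
\begin{equation}\label{e.seam}
|\Sigma(A)|\le8RL+(2R+1)^2\,\#\{\text{edges joining $A$ to $\Lambda\setminus A$}\}.
\end{equation}
Set
\[
W_A(\eta):=\sum_{v\in\Sigma(A)}\big(\|\Psi_v\|_\infty+|\eta_v|\big).
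\]
The next lemma says that one state may be used inside $A$ and another outside, at a cost carried by the seam.

\begin{lemma}\label{l.glue}
Let $\eta,\tilde\eta\in\R^\Lambda$, let $\tau^0,\tau^+,\tau^-$ be boundary conditions, and let $m_v^\pm:=\langle f_v\rangle_\Lambda^{\tau^\pm}$, computed in the field $\eta$. Then for every $A\subseteq\Lambda$,
\[
F^{\tau^0}(\tilde\eta)-F^{\tau^0}(\eta)\ge\sum_{v\in A}(\tilde\eta_v-\eta_v)m_v^++\sum_{v\in\Lambda\setminus A}(\tilde\eta_v-\eta_v)m_v^--4W_A(\eta)-2W_A(\tilde\eta).
\]
\end{lemma}

\begin{proof}
Let $G$ be the free energy obtained by deleting the terms $U_v$, $v\in\Sigma(A)$. It does not depend on the boundary condition, and $|F^\tau-G|\le W_A$ for every $\tau$. The integral defining $G$ factorizes, so $G$ is the sum of a function of the field in $A$ and a function of the field in $\Lambda\setminus A$.

Let $\zeta^+$ equal $\tilde\eta$ on $A$ and $\eta$ elsewhere. Let $\zeta^-$ equal $\eta$ on $A$ and $\tilde\eta$ elsewhere. Then
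\[
G(\tilde\eta)-G(\eta)=\big[G(\zeta^+)-G(\eta)\big]+\big[G(\zeta^-)-G(\eta)\big].
\]
By convexity of $F^{\tau^\pm}$,
\[
G(\zeta^\pm)-G(\eta)\ge\sum_{v\in\Lambda}(\zeta_v^\pm-\eta_v)m_v^\pm-W_A(\zeta^\pm)-W_A(\eta).
\]
Add these two inequalities and use $W_A(\zeta^+)+W_A(\zeta^-)=W_A(\eta)+W_A(\tilde\eta)$. Replacing $G$ by $F^{\tau^0}$ on the left side costs a further $W_A(\eta)+W_A(\tilde\eta)$.
\end{proof}

\section{Multiscale construction of the interface}\label{s.curve}

This section is purely geometric. We build a random set $A$ with a short boundary, together with many disjoint test sets. Each test set is handed to $A$ or to its complement by a fair coin, which is tossed after that set has been located. It is convenient to work on a torus, so that we can translate the picture at random.

\begin{proposition}\label{p.curve}
Let $K\ge1$, $N:=64^K$ and $\mathbb T:=(\Z/N\Z)^2$. There are integers $t_1,\dots,t_I$ and random sets $A,T_1,\dots,T_I\subseteq\mathbb T$ with the properties below. The sets are functions of a uniform point $\xi\in\mathbb T$ and of uniform signs $s_1,\dots,s_I\in\{\pm1\}$, all independent.
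\begin{enumerate}
\item[(a)] The sets $T_i$ are disjoint, $|T_i|=t_i$, and $T_i$ is determined by $\xi,s_1,\dots,s_{i-1}$. For every $z\in\mathbb T$ we have $\P(z\in T_i)=t_i/N^2$.
\item[(b)] If $s_i=1$ then $T_i\subseteq A$. If $s_i=-1$ then $T_i\cap A=\emptyset$.
\item[(c)] $\E|\partial A|\le5N$.
\item[(d)] $\sum_i\sqrt{t_i}\ge\frac13NK^{3/4}$, and $t_i\ge K^2$ for every $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We define the sets. Let $\eps$ be the integer power of $2$ with $\frac12K^{-1/2}<\eps\le K^{-1/2}$. For $1\le k\le K$, put
\[
n_k:=8^{-k}N,\qquad a_k:=\eps n_k .
\]
Both are powers of $2$, with $n_k\ge8^K$ and $a_k>8^K/(2\sqrt K)\ge4$. Note that
\begin{equation}\label{e.geom}
\sum_{j>k}a_j\le\frac{a_k}7,\qquad\sum_{j\ge1}a_j\le\frac N7 .
\end{equation}
The intervals of generation $k$ are $P=[jn_k,(j+1)n_k)$ with $0\le j<8^k$. Each of them receives an independent uniform sign $s_P$, and carries the tent function
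\[
\Delta_P(x):=2\eps\operatorname{dist}(x,\R\setminus P),
\]
whose maximum is $a_k$. Define functions on $[0,N]$ by $\varphi_0:=0$ and
\[
\varphi_k:=\varphi_{k-1}+\sum_{P\text{ of generation }k}s_P\Delta_P .
\]
For $P=[jn_k,(j+1)n_k)$, let $P':=[(j+\frac14)n_k,(j+\frac34)n_k)$ be its middle half, and set
\[
T_P:=\Big\{(x,y)\in\Z^2:\ x\in P',\ -\frac{a_k}4<y-\varphi_{k-1}(x)\le\frac{a_k}4\Big\}.
\]
Finally, let
\[
A:=\{(x,y)\in\Z^2:\ 0\le x<N,\ -N/2\le y<\varphi_K(x)\}.
\]
By \eqref{e.geom}, all these sets lie in $[0,N)\times[-N/2,N/2)$, which we identify with $\mathbb T$. We number the intervals generation by generation, and translate all the sets by $\xi$. In the next two steps we describe the sets before this translation.

\textbf{Step 2.} We check (a) and (b). Let $P$ be of generation $k$. The set $T_P$ is determined by the signs of earlier generations. It has $n_k/2$ columns of $a_k/2$ points each, so
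\begin{equation}\label{e.size}
|T_P|=\tfrac14\eps n_k^2 .
\end{equation}
The formula for $\P(z\in T_i)$ then follows from the uniform translation.

Fix an integer $x\in P'$ and suppose that $s_P=1$. Since $\Delta_P(x)\ge a_k/2$, every $(x,y)\in T_P$ satisfies
\[
y\le\varphi_k(x)-a_k/4 .
\]
On the other hand, \eqref{e.geom} gives $|\varphi_K(x)-\varphi_k(x)|\le a_k/7$. Similarly, a point $(x,y')$ in a test set of generation $k'>k$ satisfies
\[
|y'-\varphi_k(x)|\le\sum_{k<j<k'}a_j+\frac{a_{k'}}4\le\frac{a_k}7 .
\]
Hence $T_P$ lies strictly below the graph of $\varphi_K$, and misses all test sets of later generations. If $s_P=-1$, then $y\ge\varphi_k(x)+a_k/4$ on $T_P$, so $T_P$ lies strictly above the graph and again misses the later test sets. Test sets of the same generation occupy different columns. This proves (a) and (b).

\textbf{Step 3.} We check (c) and (d). For an integer $0\le x<N$, each generation contributes to $\varphi_K(x+1)-\varphi_K(x)$ a single term, equal to $\pm2\eps$ times one of its signs. This slope is therefore a sum of $K$ independent centered increments, and
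\[
\E|\varphi_K(x+1)-\varphi_K(x)|\le2\eps\sqrt K\le2 .
\]
On the torus, $\partial A$ has two vertical edges in each column. It has at most $|\varphi_K(x+1)-\varphi_K(x)|+1$ horizontal edges between the columns $x$ and $x+1$; this includes $x=N-1$, because $\varphi_K(N)=\varphi_K(0)$. Summing over $x$ gives (c).

By \eqref{e.size}, each generation contributes $\frac12\sqrt\eps N$ to $\sum_i\sqrt{t_i}$. The total is $\frac12\sqrt\eps NK\ge\frac13NK^{3/4}$. The smallest size is $\frac14\eps64^K\ge64^K/(8\sqrt K)\ge K^2$.
\end{proof}

\section{Shifting the disorder along the interface}\label{s.shift}

Fix a system satisfying (i)--(iii), integers $K,\ell\ge1$, and a box $\Lambda$ of side $L=N\ell$, where $N=64^K$. Divide $\Lambda$ into $N^2$ boxes $B_z$ of side $\ell$, indexed by $z\in\{0,\dots,N-1\}^2$, and identify this index set with $\mathbb T$. Take the random sets of Proposition \ref{p.curve}, independent of the disorder, and put
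\[
\hat A:=\bigcup_{z\in A}B_z,\qquad D_i:=\bigcup_{z\in T_i}B_z,\qquad u_i:=\frac{\lambda}{2\ell\sqrt{t_i}}\indc_{D_i}.
\]
Then $|D_i|=\ell^2t_i$ and $|u_i|=\lambda/2$. From now on $\E$ includes the auxiliary randomness. By \eqref{e.seam} and Proposition \ref{p.curve}(c),
\begin{equation}\label{e.seam2}
\E|\Sigma(\hat A)|\le C(R)L .
\end{equation}

\subsection{A shift that preserves the law}

We would like to add $s_iu_i$ to the field for every $i$. We do so only when the Metropolis rule \cite{Met} allows it. Let $V_1,\dots,V_I$ be uniform on $[0,1]$ and independent of everything else. Define the acceptance events and the shifted field by
\[
E_i:=\big\{V_i\,p_{D_i}(\eta)\le p_{D_i}(\eta+s_iu_i)\big\},\qquad\tilde\eta:=\eta+\sum_{i=1}^Is_i\indc_{E_i}u_i .
\]
Let $\mathcal G_i$ be the $\sigma$-field generated by $\xi,s_1,\dots,s_{i-1}$. The set $D_i$ is $\mathcal G_i$-measurable. By Lemma \ref{l.TV},
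\begin{equation}\label{e.reject}
\P(E_i^c\mid\mathcal G_i,s_i)=\int\big(p_{D_i}(x)-p_{D_i}(x+s_iu_i)\big)_+\,dx=r_{D_i}(u_i)=:r_i\le\frac14 .
\end{equation}
It will be important that $r_i$ does not depend on $s_i$.

\begin{lemma}\label{l.law}
The pairs $(\Psi,\tilde\eta)$ and $(\Psi,\eta)$ have the same law.
\end{lemma}

\begin{proof}
The field $\tilde\eta$ is independent of $\Psi$, so it suffices to show that $\tilde\eta$ and $\eta$ have the same law. Let $\eta^{(i)}:=\eta+\sum_{j\le i}s_j\indc_{E_j}u_j$. We show that $\eta^{(i)}$ and $\eta^{(i-1)}$ have the same law.

Condition on $\mathcal G_i$ and on $V_1,\dots,V_{i-1}$. This fixes the disjoint sets $D_1,\dots,D_i$ and does not affect the law of $(\eta,s_i,V_i)$. Outside $D_i$ the fields $\eta^{(i)}$ and $\eta^{(i-1)}$ agree, and they are a function of $\eta$ outside $D_i$. Inside $D_i$, both are functions of $(\eta|_{D_i},s_i,V_i)$, and hence are independent of the outside. There $\eta^{(i-1)}=\eta$ has density $p:=p_{D_i}$. Writing $u=u_i$, the density of $\eta^{(i)}$ on $D_i$ is
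\[
\frac12\sum_{s=\pm1}\Big[\min\{p(x-su),p(x)\}+p(x)-\min\{p(x),p(x+su)\}\Big]=p(x).
\]
So the two conditional laws coincide.
\end{proof}

\subsection{Proof of Lemma \ref{l.rec}}

Let $\tau^+$ and $\tau^-$ be arbitrary boundary conditions that are measurable functions of $(\Psi,\eta)$. Let $m_v^\pm:=\langle f_v\rangle_\Lambda^{\tau^\pm}$, computed in the original field $\eta$, and put
\[
\delta:=\E\Big[\frac1{L^2}\sum_{v\in\Lambda}(m_v^+-m_v^-)\Big].
\]
It is enough to show that
\begin{equation}\label{e.goal}
\delta\le\frac14\Phi(\ell)+\frac2K+\frac{C(R)J}{\lambda K^{3/4}} .
\end{equation}
Indeed, $\tau^\pm$ can be chosen so that $\delta$ is arbitrarily close to $\E[M_\Lambda^+-M_\Lambda^-]$, and $J\ge\lambda$. Define
\[
Y_i:=\sum_{v\in D_i}m_v^{s_i},
\]
where $m_v^{s_i}$ means $m_v^+$ if $s_i=1$ and $m_v^-$ if $s_i=-1$.

\textbf{Step 1.} We bound the total gain by the cost of the wall. Apply Lemma \ref{l.glue} to the set $\hat A$, with a deterministic $\tau^0$. By Proposition \ref{p.curve}(b), the state used on $D_i$ is $m^{s_i}$. Since $|\tilde\eta_v-\eta_v|\le\lambda/2$ for every $v$, we get
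\[
F^{\tau^0}(\tilde\eta)-F^{\tau^0}(\eta)\ge\sum_{i=1}^I\frac\lambda{2\ell\sqrt{t_i}}\,s_i\indc_{E_i}Y_i-6W_{\hat A}(\eta)-\lambda|\Sigma(\hat A)| .
\]
The free energy is integrable by (ii), so the left side has mean zero by Lemma \ref{l.law}. The set $\hat A$ is independent of the disorder. Hence (ii) and \eqref{e.seam2} give
\begin{equation}\label{e.budget}
\sum_{i=1}^I\frac\lambda{2\ell\sqrt{t_i}}\,\E\big[s_i\indc_{E_i}Y_i\big]\le7J\,\E|\Sigma(\hat A)|\le C(R)JL .
\end{equation}

\textbf{Step 2.} We compute the gain as if every shift were accepted. The sign $s_i$, the set $D_i$ and the pair $(m^+,m^-)$ are independent. Also $\P(v\in D_i)=t_i/N^2$ for every $v\in\Lambda$. Therefore
\begin{equation}\label{e.gain}
\E[s_iY_i]=\frac12\,\E\sum_{v\in D_i}(m_v^+-m_v^-)=\frac12\,\frac{t_i}{N^2}L^2\delta=\frac12t_i\ell^2\delta .
\end{equation}

\textbf{Step 3.} We estimate the loss due to rejections. Let
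\[
S^\pm:=\ell^2\sum_{z\in T_i}M_{B_z}^\pm .
\]
By \eqref{e.DLR} we have $S^-\le Y_i\le S^+$, whatever the boundary conditions $\tau^\pm$ are. Consequently
\[
s_i\indc_{E_i^c}Y_i\le\indc_{\{s_i=1\}}\indc_{E_i^c}S^+-\indc_{\{s_i=-1\}}\indc_{E_i^c}S^- .
\]
Given $\mathcal G_i$ and $s_i$, each of $S^\pm$ is a sum of $t_i$ independent terms bounded by $\ell^2$, and its law does not depend on $s_i$. Its conditional standard deviation is at most $\ell^2\sqrt{t_i}$. By \eqref{e.reject} and the Cauchy--Schwarz inequality,
\[
\Big|\E\big[\indc_{E_i^c}S^\pm\mid\mathcal G_i,s_i\big]-r_i\,\E[S^\pm\mid\mathcal G_i]\Big|\le\ell^2\sqrt{t_i}.
\]
The same factor $r_i$ appears for both signs, so only the difference of $S^+$ and $S^-$ survives when we average over $s_i$. Since $\E[S^+-S^-\mid\mathcal G_i]\le t_i\ell^2\Phi(\ell)$, we find
\begin{equation}\label{e.loss}
\E\big[s_i\indc_{E_i^c}Y_i\mid\mathcal G_i\big]\le\frac{r_i}2\,\E[S^+-S^-\mid\mathcal G_i]+\ell^2\sqrt{t_i}\le\frac18t_i\ell^2\Phi(\ell)+\ell^2\sqrt{t_i}.
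\end{equation}

\textbf{Step 4.} We combine the estimates. Subtract \eqref{e.loss} from \eqref{e.gain} and use $t_i\ge K^2$ to obtain
\[
\E\big[s_i\indc_{E_i}Y_i\big]\ge\frac12t_i\ell^2\,\Theta,\qquad\Theta:=\delta-\frac14\Phi(\ell)-\frac2K .
\]
If $\Theta\le0$, then \eqref{e.goal} holds. If $\Theta>0$, then \eqref{e.budget} and Proposition \ref{p.curve}(d) give
\[
C(R)JL\ge\frac{\lambda\ell\,\Theta}4\sum_{i=1}^I\sqrt{t_i}\ge\frac{\lambda LK^{3/4}}{12}\,\Theta .
\]
This is \eqref{e.goal}, and Lemma \ref{l.rec} is proved. \qed

\section{A Mermin--Wagner bound in dimension four}\label{s.MW}

We now prove Lemma \ref{l.rec4}. Constants in this section depend only on $n$. Fix $\ell\ge64$ and set
\[
L:=\ell^8,\qquad h:=\ell^{-4}.
\]
Let $\bb_1,\dots,\bb_n$ be the standard basis of $\R^n$. For a field $y=(y_v)$ on the torus $(\Z/L\Z)^4$, define
\[
F^\per(y):=\frac1\beta\log\int\exp\Big[\beta\sum_{u\sim v}\sigma_u\cdot\sigma_v+\beta\sum_vy_v\cdot\sigma_v\Big]\prod_v\kappa(d\sigma_v),
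\]
where the first sum runs over edges. Let $\langle\cdot\rangle$ be the corresponding Gibbs state for $y_v=\lambda g_v+h\bb_1$, and put
\[
m:=\E\langle\sigma_0\cdot\bb_1\rangle,\qquad w_v:=\langle\sigma_v\cdot\bb_2\rangle .
\]
The function $t\mapsto\E F^\per(\lambda g+t\bb_1)$ is even and convex, and its derivative at $h$ is $L^4m$. In particular $m\ge0$.

For $k\in\frac{2\pi}L\Z^4\cap(-\pi,\pi]^4$, write $\hat w(k):=\sum_ve^{ik\cdot v}w_v$. We first show that every Fourier mode of the transverse magnetization must fluctuate.

\begin{lemma}\label{l.mode}
For every $k$,
\[
L^{-4}\,\E|\hat w(k)|^2\ge\frac{\lambda^2m^4}{(|k|^2+h)^2}.
\]
\end{lemma}

\begin{proof}
Let $\Pi(\zeta):=\E F^\per(\lambda g+h\bb_1+\zeta)$. This is a smooth convex function of the deterministic field $\zeta$. Let $\chi$ be its Hessian at $\zeta=0$ in the variables $\zeta_v\cdot\bb_2$. The matrix $\chi$ is real, symmetric and translation invariant. Hence $\theta_v:=\cos(k\cdot v)$ is an eigenvector of $\chi$, with an eigenvalue $\chi(k)\ge0$.

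Let $O_\alpha$ be the rotation by the angle $\alpha$ in the plane of $\bb_1,\bb_2$, so that $O_\alpha\bb_2=\cos\alpha\,\bb_2-\sin\alpha\,\bb_1$. For $a,t\in\R$, consider the deformed energy
\[
H_t(\sigma):=\sum_{u\sim v}O_{t\theta_u}\sigma_u\cdot O_{t\theta_v}\sigma_v+\sum_v\Big[h\bb_1\cdot O_{t\theta_v}\sigma_v+(\lambda g_v+ta\theta_v\bb_2)\cdot\sigma_v\Big],
\]
and let $\psi(t):=\beta^{-1}\E\log\int e^{\beta H_t}\prod_v\kappa(d\sigma_v)$. The second derivative $\psi''(0)$ is the sum of a nonnegative variance term and the mean of $\partial_t^2H_t|_{t=0}$. Therefore
\begin{equation}\label{e.second}
\psi''(0)\ge-\sum_{u\sim v}(\theta_u-\theta_v)^2-h|\theta|^2\ge-(|k|^2+h)|\theta|^2 .
\end{equation}

Now change variables to $\sigma_v'=O_{t\theta_v}\sigma_v$. The rotated field $(O_{t\theta_v}g_v)$ has the same law as $g$. Hence $\psi(t)=\Pi(\zeta(t))$, where
\[
\zeta_v(t)=ta\theta_vO_{t\theta_v}\bb_2=ta\theta_v\bb_2-t^2a\theta_v^2\bb_1+O(t^3).
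\]
It follows that $\psi''(0)=(a^2\chi(k)-2am)|\theta|^2$. Comparing with \eqref{e.second}, we see that $a^2\chi(k)-2am+|k|^2+h\ge0$ for every real $a$. This forces
\begin{equation}\label{e.Bog}
\chi(k)\ge\frac{m^2}{|k|^2+h}.
\end{equation}

Gaussian integration by parts gives $\E[(g_u\cdot\bb_2)w_v]=\lambda\chi_{uv}$. Writing $\hat g(k):=\sum_ve^{ik\cdot v}g_v\cdot\bb_2$, we obtain
\[
\E\big[\hat w(k)\overline{\hat g(k)}\big]=\lambda L^4\chi(k),\qquad\E|\hat g(k)|^2=L^4 .
\]
By the Cauchy--Schwarz inequality, $\E|\hat w(k)|^2\ge\lambda^2L^4\chi(k)^2$. Together with \eqref{e.Bog}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.rec4}]
\textbf{Step 1.} We bound $m$ by summing Lemma \ref{l.mode} over scales. Let $B$ be a box of side $\ell$ in the torus, and let $\bar w:=\ell^{-4}\sum_{v\in B}w_v$. As in \eqref{e.DLR}, $|\bar w|$ is at most $\sup_\tau|M_B^\tau|$, computed in the field $\lambda g+h\bb_1$. By Lemma \ref{l.TV}, the law of this field on $B$ is within $h\ell^2/(2\lambda)$ of the law of $\lambda g$ in total variation. Hence
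\begin{equation}\label{e.upper}
\E\bar w^2\le X(\ell)^2+\gamma\ell^{-2}.
\end{equation}
The law of $w$ is translation invariant, so distinct Fourier modes are orthogonal and
\[
\E\bar w^2=L^{-8}\sum_k\Big|\ell^{-4}\sum_{v\in B}e^{ik\cdot v}\Big|^2\,\E|\hat w(k)|^2 .
\]
For $|k|\le1/\ell$ the first factor in the sum is at least $\cos^21$, because every point of $B$ is within distance $\ell$ of its center.

Consider the dyadic numbers $\rho\in[\ell^{-2},(2\ell)^{-1}]$. There are at least $c\log\ell$ of them. For each, the shell $\rho<|k|\le2\rho$ contains at least $c(\rho L)^4$ modes, and $|k|^2+h\le5\rho^2$ on this shell. By Lemma \ref{l.mode}, every shell contributes at least $c\lambda^2m^4$ to $\E\bar w^2$. With \eqref{e.upper}, this yields
\begin{equation}\label{e.m}
m^4\le\frac{C\gamma^2\big(X(\ell)^2+\gamma\ell^{-2}\big)}{\log\ell}.
\end{equation}

\textbf{Step 2.} We bound $X(L)$ in terms of $m$. Identify a box $\Lambda$ of side $L$ with the torus. Let $F^\tau(y)$ be the free energy in $\Lambda$ with boundary condition $\tau$, when $\lambda g$ is replaced by $y$. If we delete all terms that involve a spin outside $\Lambda^\circ$, then $F^\tau$ and $F^\per$ become equal. Therefore
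\[
\sup_\tau|F^\tau(y)-F^\per(y)|\le CL^3+2\sum_{v\in\Lambda\setminus\Lambda^\circ}|y_v|=:W(y).
\]
Let $\bb$ be one of the vectors $\pm\bb_1,\dots,\pm\bb_n$. By convexity of $F^\tau$, for every $\tau$,
\[
hL^4\,\bb\cdot M_\Lambda^\tau\le F^\per(\lambda g+h\bb)-F^\per(\lambda g)+W(\lambda g+h\bb)+W(\lambda g).
\]
By rotation invariance and convexity, the difference of the two periodic free energies has mean at most $hL^4m$. Each of them has variance at most $\lambda^2L^4$, by the Gaussian Poincar\'e inequality. The two terms $W$ have $L^2$ norm at most $C(1+\lambda)L^3$. Hence
\[
\sup_\tau\bb\cdot M_\Lambda^\tau\le m+\mathcal E_\bb,\qquad\big(\E\,\mathcal E_\bb^2\big)^{1/2}\le\frac{C\gamma}{hL}=C\gamma\ell^{-4},
\]
for some random variable $\mathcal E_\bb$. Since $|M_\Lambda^\tau|\le\sqrt n\max_\bb\bb\cdot M_\Lambda^\tau$, we obtain
\[
X(L)\le Cm+C\gamma\ell^{-4}.
\]
Raise this to the fourth power, insert \eqref{e.m} and use $\gamma\ge1$ to finish the proof.
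\end{proof}

\appendix
\section{Ground states in a weak field}\label{s.lower}

The lower bounds use the following estimate of Ding and Wirth for the greedy lattice animal, which builds on \cite{LS,Tal}.

\begin{proposition}[\cite{DW}]\label{p.animal}
There is an absolute constant $C_0<\infty$ such that the following holds. If $\Lambda\subseteq\Z^2$ is a box of side $L\ge2$ and $(g_v)$ are independent standard Gaussians, then
\[
\mathcal A(g):=\max_{\emptyset\ne A\subseteq\Lambda\ \mathrm{connected}}\frac{\big|\sum_{v\in A}g_v\big|}{|\partial A|}\qquad\text{satisfies}\qquad\E\mathcal A(g)\le C_0(\log L)^{3/4},
\]
where $\partial A$ is the edge boundary in $\Z^2$.
\end{proposition}

Consider a Potts model with coupling $J_0>0$ and deterministic fields $h^1,\dots,h^q$, that is,
\[
U_v=J_0\sum_{i=1}^2\indc_{\{\sigma_v=\sigma_{v+e_i}\}}+h_v^{\sigma_v}.
\]

\begin{lemma}\label{l.ground}
If $\max_j\mathcal A(h^j)<J_0/4$ and the boundary condition is constant, then the constant configuration is the unique maximizer of $\sum_{v\in\Lambda}U_v$.
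\end{lemma}

\begin{proof}
Let the boundary color be $j$, and let $\sigma$ be a configuration with $D>0$ disagreeing edges. Let $A$ range over the monochromatic components of $\sigma$ whose color $c(A)$ is not $j$. These lie in $\Lambda^\circ$, and $\sum_A|\partial A|\le2D$. Relative to the constant configuration, the value of $\sum_{v\in\Lambda} U_v$ at $\sigma$ is
\[
-J_0D+\sum_A\sum_{v\in A}\big(h_v^{c(A)}-h_v^j\big)\le-J_0D+4D\max_i\mathcal A(h^i)<0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Corollary \ref{c.Potts}]
Suppose that $16qC_0\lambda(\log L)^{3/4}\le1$. By Proposition \ref{p.animal} and Markov's inequality, the hypothesis of Lemma \ref{l.ground} holds for $J_0=1$ and $h^j=\lambda g^j$ with probability at least $\frac34$. On this event and at $\beta=\infty$, the boundary color $1$ gives $M_\Lambda^\tau=1$ and the boundary color $2$ gives $M_\Lambda^\tau=0$. Thus $\E[M_\Lambda^+-M_\Lambda^-]\ge\frac34$ for all $L\le\exp(c\lambda^{-4/3})$.
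\end{proof}

\begin{proof}[Proof of \eqref{e.converse}]
Take $S=\{1,2\}$ with the uniform measure, and
\[
\Psi_v=\frac J{10}\sum_{i=1}^2\indc_{\{\sigma_v=\sigma_{v+e_i}\}},\qquad\eta_v=\lambda g_v,\qquad f_v=a(L)\indc_{\{\sigma_v=1\}},
\]
where
\[
a(L):=\min\Big\{1,\frac J{160C_0\lambda(\log L)^{3/4}}\Big\}.
\]
Conditions (i)--(iii) hold, since $\frac15+\sqrt{2/\pi}<1$. With probability at least $\frac34$ we have $a(L)\lambda\mathcal A(g)<J/40$, and then Lemma \ref{l.ground} applies. Comparing the two constant boundary conditions, we get
\[
\lim_{\beta\to\infty}\E[M_\Lambda^+-M_\Lambda^-]\ge\tfrac34a(L).
\]
So \eqref{e.converse} holds for all large $\beta$.
\end{proof}

\begin{remark}\label{r.single}
The last example depends on $L$, but such examples can be stacked. Given a sequence $(L_j)_{j\ge1}$, let $S=\{1,2\}^{\mathbb N}$ with the uniform product measure. Let $\Psi_v$ and $f_v$ be the sums over $j$ of $2^{-j}$ times the functions above, taken with $L=L_j$ and applied to the $j$-th coordinate of the spins. Conditions (i)--(iii) still hold, and the layers are independent given $\eta$. Changing the boundary condition in layer $j$ only, we see that for a box of side $L_j$,
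\[
\sup_\beta\E[M_\Lambda^+-M_\Lambda^-]\ge\tfrac34\,2^{-j}a(L_j).
\]
The $L_j$ may grow as fast as we like. Hence, for every positive function $\omega(L)=o((\log L)^{-3/4})$, there is one translation invariant Hamiltonian for which $\sup_\beta\E[M_\Lambda^+-M_\Lambda^-]$ is not $O(\omega(L))$.
\end{remark}

\end{document}
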